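\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\Sp}{\mathbb{S}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}\newcommand{\gs}{\gtrsim}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cT}{\mathcal{T}}\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\om}{\omega}\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The cubic Dirac equation]{The cubic Dirac equation: Anisotropic small data and blow-up in $H^{\frac12}(\R^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The massive cubic Dirac equation in the plane is shown to be globally well-posed, with scattering, for small data having $\sigma$ derivatives in all directions and $\frac12-\sigma$ further derivatives in one direction, for any $0<\sigma<\frac12$. These critical spaces strictly contain $H^{\frac12}(\R^2)$, and the result fails for $\sigma=0$. Smallness cannot be dropped: solutions with data in $H^{\frac12}(\R^2)$ can blow up in finite time, even if the data are arbitrarily small in $B^{1/2}_{2,q}$, $q>2$.
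\end{abstract}

\maketitle

\section{Introduction and main results}

We study two questions raised by the critical small data theory of the cubic Dirac equation in the plane: how much regularity it requires, and whether smallness is needed for global existence. Both answers depend on the effect of a wave on a wave of much higher frequency that crosses it.

Free Klein-Gordon waves in two dimensions obey no $L^2_tL^\infty_x$ estimate. For a null form, the bilinear $L^2_{t,x}$ bound which such an estimate would imply still holds, at the price of half a derivative on the factor of lower frequency. Lorentz invariance suggests that this half derivative is only needed transversally to the direction of propagation. On the other hand, the bound is saturated: a wave of critical size changes the amplitude of a rapidly oscillating wave by a factor which does not tend to $1$ as the frequency grows. The first observation leads to larger spaces of data, and the second to blow-up.

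For $M\neq0$ and $\psi:\R\times\R^2\to\C^2$, the equation is
\begin{equation}\label{dirac}
(-i\gamma^\mu\partial_\mu+M)\psi=\la\gamma^0\psi,\psi\ra\psi,
\end{equation}
where $\gamma^0=\sigma_3$, $\gamma^1=i\sigma_2$, $\gamma^2=-i\sigma_1$ in terms of the Pauli matrices. The critical Sobolev space is $H^{\frac12}(\R^2)$.

Pecher \cite{Pe} proved local well-posedness in $H^s$, $s>\frac12$. Global well-posedness and scattering for small critical data are due to Bournaveas and Candy \cite{BC} for $M=0$ and to Bejenaru and Herr \cite{BH} for $M\ne0$. Both works build on Tataru's null frames \cite{Tat}. Candy and Herr \cite{CH23} gave a proof which is uniform in the mass. Local well-posedness for large $H^{\frac12}$ data is noted in \cite{BC,CH23}. Large global solutions are known near Majorana data \cite{CH18,CH23} and for a class of regular data \cite{DLZ}. Very recently, Candy, Herr and Nakanishi \cite{CHN} constructed them in the non-relativistic regime from scattering solutions of the cubic Schr\"odinger equation. We know of no global result for $M\neq0$ in a space larger than $H^{\frac12}$, and of no blow-up result for \eqref{dirac}.

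For $0\le\sigma\le\frac12$ define $\cH^\sigma$ by the norm
\[
\|f\|_{\cH^\sigma}=\big\|\la D\ra^\sigma\la D_2\ra^{\frac12-\sigma}f\big\|_{L^2(\R^2)},\qquad D=-i\nabla,\quad D_2=-i\partial_{x_2}.
\]
All these spaces are critical. They increase strictly as $\sigma$ decreases, from $\cH^{\frac12}=H^{\frac12}$ to $\cH^0=L^2_{x_1}H^{1/2}_{x_2}$, and $\cH^\sigma\not\subset H^s$ if $s>\sigma$. The solution space $X^\sigma\subset C_b(\R;\cH^\sigma)$ is defined in Section \ref{s:spaces}.

\begin{thm}\label{t:small}
Let $M\ne0$ and $0<\sigma<\frac12$. There is $\ve>0$ such that for $\|f\|_{\cH^\sigma}\le\ve$ the equation \eqref{dirac} has a unique global solution $\psi\in X^\sigma$ with $\psi(0)=f$. It scatters in $\cH^\sigma$ as $t\to\pm\infty$, and on this ball the flow map is Lipschitz with respect to both $\cH^\sigma$ and $L^2$.

If also $f\in H^s$ for some $0<s<1$, with norm of any size, then $\psi\in C_b(\R;H^s)$, and scattering and continuous dependence hold in $H^s$.
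\end{thm}

Taking $s=\frac12$ recovers the main theorem of \cite{BH}, which our proof does not use. The range of $\sigma$ is optimal. A solution on $I$ is called \emph{smooth} if it belongs to $C(I;H^k)$ for all $k$.

\begin{thm}\label{t:infl}
Let $M\neq0$. For all $\eta,T>0$ there is a smooth solution of \eqref{dirac} on $[0,T]$ with $\|\psi(0)\|_{\cH^0}\le\eta$ and $\|\psi(T)\|_{\cH^0}\ge\eta^{-1}$.
\end{thm}

Solitary waves show that large solutions need not scatter, but they leave open whether \eqref{dirac} is globally well-posed in $H^{\frac12}$. It is not.

\begin{thm}\label{t:blow}
Let $M\ne0$. There is $C_0$ such that for all $T>0$ and all sufficiently small $\ve>0$ the equation \eqref{dirac} has a solution $\psi\in C([0,T);H^{\frac12})$ with
\[
\|\psi(0)\|_{B^{1/2}_{2,q}}\le C_0\ve^{1-\frac2q}\quad(2\le q\le\infty),\qquad \lim_{t\uparrow T}\|\psi(t)\|_{H^{1/2}}=\infty .
\]
Moreover, there are smooth solutions $\psi_n$ on $[0,T]$ such that $\psi_n\to\psi$ in $C([0,T'];H^{\frac12})$ for every $T'<T$, and $\|\psi_n(T)\|_{H^{1/2}}\to\infty$.
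\end{thm}

By the last statement, no continuous flow on $H^{\frac12}$ which extends the classical one can be global. The case $q>2$ shows that the square summability in the theorem of \cite{BH} is optimal. It also bears on the problem, raised in \cite[Remark 1.3]{CH23}, of extending the theory to large dispersed solutions: data which are bounded in $H^{\frac12}$ and arbitrarily small in $B^{1/2}_{2,\infty}$ can blow up. Our data are rough. We do not prove that they can be taken in $H^s$ with $s>\frac12$, and blow-up from smooth data remains open.

Let us indicate the ideas and their sources. In a real (Majorana) representation the nonlinearity is built from the determinant on $\C^2$. A Fierz identity then lets us pair the four factors of the dual form at will, so that both low frequency factors sit in null forms with high frequency ones. (Fierz identities are used in \cite{BC} to identify the null structure.) This reduces Theorem \ref{t:small} to three estimates for free waves. We transfer them to spaces of finite $p$-variation, as in \cite{KT,HHK}. Working with $p<2$ is an idea of \cite{CH23}, which relies on the bilinear restriction theory of \cite{Ca}. Here an elementary $TT^*$ argument replaces that theory.

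For Theorem \ref{t:blow} we add infinitely many small waves of rapidly increasing frequency, all focusing at one point. By geometric optics (see \cite{Ra}), the amplitude of each wave is changed along its rays by the earlier ones. We use three families of rays and arrange that waves from each family amplify the preceding family, cyclically. Then waves of equal size at the focus come from geometrically decaying data. Layers which amplify their successors occur in blow-up constructions for the Euler equations \cite{CM,ABC,Zh}, although the mechanism there is different.

Section \ref{s:lin} contains the linear estimates and Section \ref{s:null} the null structure. The function spaces are introduced in Section \ref{s:spaces} and the multilinear estimates are proved in Section \ref{s:bil}. Theorem \ref{t:small} is proved in Section \ref{s:non}. Section \ref{s:go} treats high frequency waves on a smooth background, and Section \ref{s:blow} deduces Theorems \ref{t:infl} and \ref{t:blow}.

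\subsection{Notation}
By scaling we assume $|M|=1$. For $a,b\in\C^2$, the bar denotes complex conjugation, $a\cdot b=a_1b_1+a_2b_2$, and $a\wedge b=a_1b_2-a_2b_1=Ja\cdot b$. Here and below,
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \alpha^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\alpha^2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The operator $\cD=\partial_t+\alpha\cdot\nabla-MJ$ has real coefficients. Its unitary group is
\[
U(t)=\sum_\pm e^{\mp it\la D\ra}\Pi_\pm(D),\qquad \Pi_\pm(\xi)=\tfrac12\big(1\pm\la\xi\ra^{-1}(\alpha\cdot\xi+iMJ)\big).
\]
We write $U_0(t)$ for the group with $M=0$. A \emph{free wave} is a function $\phi=U(t)f$, and $\|\phi\|:=\|f\|_{L^2}$. On an interval $I$ with base point $t_0$ we put $\cI F(t)=\int_{t_0}^tU(t-t')F(t')dt'$.

Let $x^\circ=x/|x|$. For $\om=(\cos\vartheta,\sin\vartheta)$ with $-\frac\pi3\le\vartheta<\frac{5\pi}3$, let $\om^\perp=J\om$ and $e_\om=(\cos\frac\vartheta2,\sin\frac\vartheta2)$. Then
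\begin{equation}\label{eom}
\begin{gathered}
(\alpha\cdot\om)e_\om=e_\om,\qquad (1-\alpha\cdot\om)a\cdot\bar a=2|e_\om\wedge a|^2,\\
2(e_\om\wedge e_{\om'})^2=1-\om\cdot\om'.
\end{gathered}
\end{equation}
The numbers $\lambda,\mu,\nu\geq1$ are dyadic. $P_\lambda$ is the sharp Fourier projection to $\{\lambda\le\la\xi\ra<2\lambda\}$. For $\mu\le\lambda$, $P_{\lambda,\mu}$ projects to the part of this set where $\mu\le\la\xi_2\ra<2\mu$. Finally, $\tilde P_\lambda$ is a standard smooth, real, radial cutoff to frequency $\approx\lambda$ (to frequency $\ls1$ if $\lambda=1$) with $\tilde P_\lambda P_\lambda=P_\lambda$.

\section{Linear estimates}\label{s:lin}

\subsection{Energy estimates on null surfaces}
The following is the classical flux bound. For planes, compare \cite[Subsection 1.1]{BC}.

\begin{lem}\label{l:flux}
Let $(\varphi,\om)$ be one of the pairs $(t-|x|,x^\circ)$, $(t+|x|,-x^\circ)$, or $(t-x\cdot\om,\om)$ with fixed $\om\in\Sp^1$. For every free wave $w$ and $0\le k\in L^1(\R)$,
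\[
\int k(\varphi)|e_\om\wedge w|^2dxdt\le\|k\|_{L^1}\|w\|^2 .
\]
\end{lem}

\begin{proof}
In each case $\partial_t\varphi=1$ and $\nabla\varphi=-\om$. Let $H(s)=\int_{-\infty}^sk$. The conservation law $\partial_t|w|^2+\partial_j(\alpha^jw\cdot\bar w)=0$ and \eqref{eom} give
\[
\frac d{dt}\int H(\varphi)|w|^2dx=2\int k(\varphi)|e_\om\wedge w|^2dx .
\]
Now integrate in time.
\end{proof}

\subsection{Kernel estimates}
Let $K_\lambda(t,\cdot)$ be the kernel of $U(t)\tilde P_\lambda^2$. We use the standard dispersive estimate (see \cite[Section 2]{BH})
\begin{equation}\label{disp}
|K_\lambda(t,x)|\ls\lambda^2|t|^{-1},
\end{equation}
and a refinement which takes the matrix structure into account.

\begin{lem}\label{l:ker}
Let $\lambda\ge2$, $R\ge\lambda^{-1}$, $\theta=(\lambda R)^{-\frac12}+\lambda^{-1}$ and $h=R\theta^2$. Put $|a|_\om=|e_\om\wedge a|+\theta|a|$. For $R\le t\le2R$ and $a,b\in\C^2$,
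\[
|Ja\cdot K_\lambda(t,x)Jb|\ls\frac{\lambda\theta}h\Big\la\frac{t-|x|}h\Big\ra^{-2}|a|_{x^\circ}|b|_{x^\circ}.
\]
\end{lem}

\begin{proof}
Split $K_\lambda$ according to the sign $\pm$ and substitute $\xi\to\pm\xi$. Then decompose smoothly into sectors with aperture a small multiple of $\theta$. On the sector with center $\om$ write $\xi=\lambda\eta_1\om+\lambda\theta\eta_2\om^\perp$, so that $\eta_1\approx1$ and $|\eta_2|\ls1$. We have
\[
\la\xi\ra-\xi\cdot\om=\lambda\theta^2q(\eta),\qquad q(\eta)=\frac{(\lambda\theta)^{-2}+\eta_2^2}{\eta_1+\la\xi\ra/\lambda},
\]
and $q$ is bounded in $C^\infty$. In the basis $(e_\om,Je_\om)$, the $(j,k)$ entry of $\Pi_\pm(\pm\xi)$ is therefore $\theta^{j+k-2}$ times a function of $\eta$ which is bounded in $C^\infty$. The first component of $Ja$ in this basis is $a\wedge e_\om$.

With $\Lambda=\lambda\theta^2R\geq1$, the phase is
\[
\pm(x\cdot\xi-t\la\xi\ra)=\pm\Lambda\Big(\frac{x\cdot\om-t}h\eta_1+\frac{x\cdot\om^\perp}{R\theta}\eta_2-\frac tRq(\eta)\Big).
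\]
If $\Lambda\ge4$, then $\lambda\theta\approx1$ and $|\det q''|\approx1$, because the Hessian of $\la\xi\ra$ has determinant $\la\xi\ra^{-4}$. Let
\[
m=1+|x\cdot\om-t|/h+|x\cdot\om^\perp|/(R\theta).
\]
We use stationary phase if $m\ls1$ and integrate by parts if $m\gg1$. The sector then contributes at most
\[
C\lambda^2\theta\Lambda^{-1}m^{-10}|a|_\om|b|_\om=C\lambda\theta h^{-1}m^{-10}|a|_\om|b|_\om .
\]
Since $|x-t\om|\ls mR\theta$, we have $|x^\circ-\om|\ls m\theta$. Hence $|a|_\om\ls m|a|_{x^\circ}$ and $|t-|x||\ls m^3h$. Consequently
\[
m^{-8}\ls\la(t-|x|)/h\ra^{-2}\la|x^\circ-\om|/\theta\ra^{-2},
\]
and we can sum over the sectors.
\end{proof}

\section{Reduction and null structure}\label{s:null}

Multiply \eqref{dirac} by $i\gamma^0$ and apply the unitary change of basis which takes $(\sigma_1,\sigma_2,\sigma_3)$ to $(\sigma_3,\sigma_1,\sigma_2)$. Since $-i\sigma_2=J$, the equation becomes
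\begin{equation}\label{real}
\cD\psi=\cN(\psi):=i\,\cT(\bar\psi,\psi,\psi),\qquad\cT(a,b,c)=(a\wedge b)Jc .
\end{equation}
We work with \eqref{real} from now on. Note that real free waves of any size solve it.

For $a,b,c,d\in\C^2$ we have $\cT(a,b,c)\cdot d=(a\wedge b)(c\wedge d)$ and the Fierz (or Pl\"ucker) identity
\[
(a\wedge b)(c\wedge d)=(a\wedge c)(b\wedge d)-(b\wedge c)(a\wedge d).
\]
Thus, if $(\phi,\phi',w)$ is any permutation of $(a,b,c)$, then
\begin{equation}\label{fierz}
\cT(a,b,c)\cdot d=c_1(\phi\wedge w)(\phi'\wedge d)+c_2(\phi'\wedge w)(\phi\wedge d),
\end{equation}
with $c_1,c_2\in\{0,\pm1\}$ depending only on the permutation.

For each proper orthochronous Lorentz transformation $L$ there is a real matrix $S$ with $\det S=1$ such that $w\mapsto S\,w\circ L^{-1}$ maps free waves to free waves and preserves $\|w\|$, see \cite{Th}. One takes $S=e^{\vartheta J/2}$ for rotations and $S=e^{s\alpha^1/2}$ for boosts in $x_1$. Since $Sa\wedge Sb=a\wedge b$, the norm $\|\phi\wedge w\|_{L^2(\R^{1+2})}$ is invariant as well.

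Finally, smooth data give unique local smooth solutions, and these persist as long as the $H^1$ norm is bounded. This follows from the energy estimate $\frac d{dt}\|\psi\|_{H^k}\ls\|\psi\|_{L^\infty}^2\|\psi\|_{H^k}$ and the inequality
\[
\|\psi\|_{L^\infty}^2\ls(1+\|\psi\|^2_{H^1})\log(2+\|\psi\|_{H^2})
\]
of Brezis and Gallou\"et \cite{BG}.

\section{Function spaces}\label{s:spaces}

Fix $0<\sigma<\frac12$ and define $p\in(1,2)$ and $\beta>0$ by
\[
\frac1p=\frac12+\frac\sigma{22},\qquad\beta=\frac\sigma{144}.
\]
For an interval $I$, let $V^p=V^p(I)$ be the Banach space of continuous $\psi:I\to L^2$ for which
\[
\|\psi\|_{V^p}=\|\psi\|_{L^\infty_tL^2_x}+\sup_{(t_j)}\Big(\sum_j\|U(-t_{j+1})\psi(t_{j+1})-U(-t_j)\psi(t_j)\|_{L^2}^p\Big)^{\frac1p}
\]
is finite. The supremum is over finite increasing sequences in $I$. The space $X=X^\sigma(I)$ has the norm
\[
\|\psi\|_X^2=\sum_{\mu\le\lambda}\lambda^{2\sigma}\mu^{1-2\sigma}\|P_{\lambda,\mu}\psi\|_{V^p}^2 .
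\]
Both norms are invariant under conjugation and spatial translations. Clearly $X\subset V^p\cap C_b(I;\cH^\sigma)$ and $\|U(t)f\|_X\approx\|f\|_{\cH^\sigma}$. We also have
\[
\|P_\lambda\psi\|_X\ls\lambda^{\frac12}\|P_\lambda\psi\|_{V^p},\qquad\|\cI F\|_{V^p}\ls\|F\|_{L^1_tL^2_x}.
\]
We prove all estimates on compact intervals, with constants independent of the interval. They then hold on $\R$.

A \emph{step wave with $N$ steps} is a function $\sum_{j\le N}1_{I_j}(t)\phi_j$, where the $I_j\subset I$ are disjoint intervals and the $\phi_j$ are free waves with $\|\phi_j\|\le1$. The next lemma is a form of the standard decomposition from \cite{KT,HHK}.

\begin{lem}\label{l:step}
{\rm i)} If $\|\psi\|_{V^p}\le1$, then $\psi=C\sum_{n\ge0}2^{-n/p}\psi^n$, where $\psi^n$ is a step wave with $O(2^n)$ steps. Any restriction on the spatial Fourier support of $\psi$ is inherited by $\psi^n$.

{\rm ii)} Let $F\in L^1(I;L^2)$ and $\gamma<1-\frac1p$. If $|\int F\cdot d\,dxdt|\le N^\gamma$ for all step waves $d$ with $N$ steps and all $N$, then $\|\cI F\|_{V^p}\ls1$.
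\end{lem}

\begin{proof}
i) Let $u(t)=U(-t)\psi(t)$. Starting at the left endpoint, stop each time $u$ has moved by $2^{-n/p}$. This happens at most $2^n$ times. It produces a step function $u_n$, taking values of $u$, with $\|u-u_n\|_{L^\infty L^2}\le2^{-n/p}$. Now write $u=u_0+\sum_{n\geq1}(u_n-u_{n-1})$.

ii) Let $\frac1{p'}=1-\frac1p$. By duality we must bound $\sum_j\int_{I_j}\int F\cdot\phi_j$ for disjoint intervals $I_j$ and free waves with $\sum_j\|\phi_j\|^{p'}\le1$. There are at most $2^{n+1}$ indices with $2^{-n-1}<\|\phi_j\|^{p'}\le2^{-n}$. They contribute $O(2^{n\gamma-n/p'})$, which is summable.
\end{proof}

For smooth $w$ we define the trace on the null rays through the origin,
\[
A_w(t,\om)=e_\om\wedge w(t,t\om).
\]

\begin{lem}\label{l:trace}
$\|A_w(\cdot,\om)\|_{L^2(I)}^2\ls\|w\|_{V^p}\|\om^\perp\cdot\nabla w\|_{V^p}$.
\end{lem}

\begin{proof}
Since $p<2$, Lemmas \ref{l:flux} and \ref{l:step} give
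\[
\int_I\int k(t-x\cdot\om)|e_\om\wedge w|^2dxdt\ls\|k\|_{L^1}\|w\|_{V^p}^2
\]
for bounded $k\geq0$. Letting $k\to\delta_0$, we bound $e_\om\wedge w(t,t\om+y\om^\perp)$ in $L^2_{t,y}$ by $\|w\|_{V^p}$. Apply this also to $\om^\perp\cdot\nabla w$, and use $|g(0)|^2\ls\|g\|_{L^2}\|g'\|_{L^2}$ in the variable $y$.
\end{proof}

\section{Bilinear and trilinear estimates}\label{s:bil}

\begin{pro}\label{p:bil}
Let all waves below be free and of norm at most $1$, and let $\phi=P_\lambda\phi$.

{\rm i)} If $\xi^\circ$ lies in an arc of length $\theta\ge\lambda^{-1}$ on the Fourier support of $\phi$, then $\|\phi\wedge w\|_{L^2}\ls(\lambda\theta)^{\frac12}$. In particular,
\begin{equation}\label{bil1}
\|\phi\wedge w\|_{L^2}\ls\lambda^{\frac12},\qquad\|P_{\lambda,\mu}\phi\wedge w\|_{L^2}\ls\mu^{\frac12}.
\end{equation}

{\rm ii)} For $N$ disjoint bounded intervals $I$ and waves $w_I$,
\begin{equation}\label{bil2}
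\sum_I\|\phi\wedge w_I\|^2_{L^2(I\times\R^2)}\ls\lambda N^{\frac45}.
\end{equation}

{\rm iii)} If $\phi'=P_{\lambda'}\phi'$ with $\lambda'\ge\lambda$, then for every bounded interval $I$,
\begin{equation}\label{bil3}
\Big|\int_I\int(\phi\wedge w)(\phi'\wedge d)\,dxdt\Big|\ls(\lambda\lambda')^{\frac12}(\lambda/\lambda')^{\frac1{12}}.
\end{equation}
\end{pro}

No frequency localization is imposed on $w$, $w_I$ or $d$.

\begin{proof}
i) By the triangle and Cauchy--Schwarz inequalities we may assume that $\theta=\lambda^{-1}$ and $\phi=\Pi_\pm(D)\phi$. Then $\la\xi\ra\la\xi'\ra-\xi\cdot\xi'\ls1$ for any two points of the Fourier support. After a Lorentz transformation, the support is thus contained in $\{|\xi|\le C\}$, and we must show $\|\phi\wedge w\|_{L^2}\ls1$.

Fix $C'\gg C$. For the part of $w$ with $|\xi|\le C'$ we use the estimate $\|U(t)f\|_{L^4_{t,x}}\ls\|f\|_{H^{1/2}}$ of Strichartz \cite{St}. We split the rest by sign and into unit squares in $\xi$. The products with $\phi$ have boundedly overlapping Fourier supports, so it suffices to treat one square. Let $\om$ be the direction of its center. For $|\xi|\le C$ and $\zeta-\xi$ in the square,
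\[
|\om\cdot\nabla_\xi(\la\xi\ra\pm\la\zeta-\xi\ra)|\gs1 .
\]
Hence the integral of $\delta(\tau-\la\xi\ra\mp\la\zeta-\xi\ra)$ over these $\xi$ is bounded uniformly in $(\tau,\zeta)$. Plancherel's theorem and Cauchy--Schwarz give the claim. For \eqref{bil1}, note that the support of $P_{\lambda,\mu}$ is covered by two sectors of aperture $O(\mu/\lambda)$.

ii) It suffices to show, for $0<\eta\le1$, that the number of intervals with
\[
\|\phi\wedge w_I\|^2_{L^2(I\times\R^2)}\ge\eta\lambda
\]
is $O(\eta^{-5})$. Indeed, the $k$-th largest term in \eqref{bil2} is then $O(\lambda k^{-\frac15})$. So assume that all $N$ intervals have this property. Bernstein's inequality gives $|I|\gs\eta/\lambda$. Define
\[
S_Ig=1_I(t)\,(U(t)\tilde P_\lambda g)\wedge w_I .
\]
By i), $\|S_I\|_{L^2_x\to L^2_{t,x}}^2\ls\lambda$.

Let $L=C\eta^{-4}$ with $C$ large. Call $(I,I')$ \emph{close} if $\dist(I,I')<L\ell$, where $\ell=\min(|I|,|I'|)$. Each $I$ is close to $O(L)$ intervals of at least its own length, so there are $O(NL)$ close pairs.

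Suppose that $(I,I')$ is not close and that $I$ is the later interval. The operator $S_IS_{I'}^*$ has the kernel
\[
Jw_I(t,x)\cdot K_\lambda(t-t',x-x')J\bar w_{I'}(t',x').
\]
Split it into pieces with $R\le t-t'<2R$. Only dyadic $R\gs L\ell$ occur, and these satisfy $R\geq\lambda^{-1}$. By \eqref{disp}, each piece has Hilbert--Schmidt norm $O(\lambda^2(\ell/R)^{\frac12})$.

For $\lambda\ge2$ we have a second bound. With $\theta,h$ as in Lemma \ref{l:ker}, Lemma \ref{l:flux} and $\theta^2R=h$ give
\[
\sup_{t,x}\int_{R\le t-t'<2R}\frac{\lambda\theta}h\Big\la\frac{t-t'-|x-x'|}h\Big\ra^{-2}|w_{I'}(t',x')|^2_{(x-x')^\circ}dx'dt'\ls\lambda\theta .
\]
The same holds for $w_I$, with the primed and unprimed variables exchanged. By Lemma \ref{l:ker} and Cauchy--Schwarz, the piece has norm $O(\lambda\theta)$.

For all $\lambda\geq1$, the norm of the piece is therefore at most a constant times
\[
\lambda(\lambda R)^{-\frac12}+\min\big(1,\lambda^2(\ell/R)^{\frac12}\big)\le\lambda(\lambda R)^{-\frac12}+\lambda(\ell/R)^{\frac14}.
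\]
Summing over $R$, and taking $C$ large, we obtain
\[
\|S_IS_{I'}^*\|\ls\lambda\big((L\eta)^{-\frac12}+L^{-\frac14}\big)\ll\eta\lambda .
\]
Choose unit vectors $F_I$ with $\la S_I\phi(0),F_I\ra\ge(\eta\lambda)^{\frac12}$. Then
\[
N^2\eta\lambda\le\Big\|\sum_IS_I^*F_I\Big\|_{L^2}^2\le O(NL\lambda)+\tfrac12N^2\eta\lambda,
\]
so that $N\ls L/\eta\ls\eta^{-5}$.

iii) Let $r^3=\lambda'/\lambda$. By \eqref{bil1} we may assume that $r$ is large. The function $F=\phi\wedge w$ satisfies $\|F\|_{L^2}\ls\lambda^{\frac12}$ and $\|F\|_{L^\infty L^2}\ls\lambda$. Its space-time Fourier support lies in $\{||\tau|-\la\zeta\ra|\ls\lambda\}$.

Write $1_I=\chi_1+\chi_2$, where $\chi_1$ has frequencies $|\tau|\le r\lambda/2$, $|\chi_1|\ls1$ and $\|\chi_2\|_{L^2}\ls(r\lambda)^{-\frac12}$. Then $\|\chi_2F\|_{L^2}\ls(\lambda/r)^{\frac12}$, which is acceptable by \eqref{bil1}. Next, $\chi_1F=Q(\chi_1F)$, where $Q$ is the Fourier projection to $\{||\tau|-\la\zeta\ra|\le r\lambda\}$. It remains to prove
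\[
\|Q(\phi'\wedge d)\|_{L^2}\ls r^{-\frac14}(\lambda')^{\frac12}.
\]

The frequencies of $d$ below $\lambda'/r$ contribute $O((\lambda'/r)^{\frac12})$, by \eqref{bil1} with $d$ as the localized factor. For the rest, write the space-time frequencies of $\phi'$ and $d$ as $\pm(-\la\xi\ra,\xi)$ and $\pm'(-\la\xi'\ra,\xi')$. Their sum $(\tau,\zeta)$ satisfies
\[
|\tau^2-|\zeta|^2-2|=2(\la\xi\ra\la\xi'\ra-\xi\cdot\xi')\gs|\xi||\xi'|\angle(\xi,\xi')^2 .
\]
On the support of $Q$, the left side is $O(r\lambda\max(|\xi|,|\xi'|))$. Since $|\xi|,|\xi'|\gs r^2\lambda$, it follows that $\angle(\xi,\xi')\ls r^{-\frac12}$. Decompose $\phi'$ and $d$ by sign and into sectors of aperture $r^{-\frac12}$. Each piece of one factor interacts with $O(1)$ pieces of the other, so i) and Cauchy--Schwarz complete the proof.
\end{proof}

\begin{pro}\label{p:tri}
Let $\psi_1,\psi_2,\psi_3\in V^p$. Let $\{i,j\}$ and $\{k,l\}$ be two-element subsets of $\{1,2,3\}$, possibly equal. Assume that $\psi_n=P_{\lambda_n,\mu_n}\psi_n$ for $n\in\{i,j,k,l\}$, and that $\lambda_i\le\lambda_j$. Then
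\[
\|\cI\cT(\psi_1,\psi_2,\psi_3)\|_{V^p}\ls(\mu_k\mu_l)^{\frac{1-\sigma}2}(\lambda_i\lambda_j)^{\frac\sigma2}\Big(\frac{\lambda_i}{\lambda_j}\Big)^\beta\prod_{n=1}^3\|\psi_n\|_{V^p}.
\]
\end{pro}

\begin{proof}
First let $\psi_n$ be step waves with $N_n$ steps, and let $d$ be a step wave with $N_0$ steps. Put $N=N_1N_2N_3$ and $Y=|\int\cT(\psi_1,\psi_2,\psi_3)\cdot d\,dxdt|$. We claim that
\begin{align*}
Y&\ls(\mu_k\mu_l)^{\frac12}N^{\frac12}N_0^{\frac12},\\
Y&\ls(\lambda_i\lambda_j)^{\frac12}N^{\frac12}N_0^{\frac25},\\
Y&\ls(\lambda_i\lambda_j)^{\frac12}(\lambda_i/\lambda_j)^{\frac1{12}}NN_0 .
\end{align*}
For the first bound, use \eqref{fierz} with $(\phi,\phi')=(\psi_k,\psi_l)$ and Cauchy--Schwarz. The squared $L^2$ norm of each wedge product is a sum over pairs of steps, to which \eqref{bil1} applies. For the second, do the same with $(\psi_i,\psi_j)$, but use \eqref{bil2} for the product containing $d$. For the third, use \eqref{fierz} with $(\psi_i,\psi_j)$ and apply \eqref{bil3} to each quadruple of steps.

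The geometric mean with the weights $1-\sigma$, $\frac{11}{12}\sigma$, $\frac1{12}\sigma$ is
\[
Y\ls(\mu_k\mu_l)^{\frac{1-\sigma}2}(\lambda_i\lambda_j)^{\frac\sigma2}(\lambda_i/\lambda_j)^\beta N^{\frac12+\frac\sigma{24}}N_0^{\frac12-\frac\sigma{20}}.
\]
We have $\frac12+\frac\sigma{24}<\frac1p$ and $\frac12-\frac\sigma{20}<1-\frac1p$. Hence the two parts of Lemma \ref{l:step} give the result.
\end{proof}

\section{The Dirac nonlinearity}\label{s:non}

\begin{thm}\label{t:non}
For $\psi_1,\psi_2,\psi_3\in X$,
\begin{equation}\label{nonX}
\|\cI\cT(\psi_1,\psi_2,\psi_3)\|_X\ls\|\psi_1\|_X\|\psi_2\|_X\|\psi_3\|_X .
\end{equation}
Moreover, if $(\phi,\phi',w)$ is any permutation of $(\psi_1,\psi_2,\psi_3)$, then
\begin{equation}\label{nonV}
\begin{split}
\|\cI\cT(\psi_1,\psi_2,\psi_3)\|_{V^p}&\ls\|w\|_{V^p}\sum_{\nu,\nu'}\min\Big(\frac\nu{\nu'},\frac{\nu'}\nu\Big)^\beta\|P_\nu\phi\|_X\|P_{\nu'}\phi'\|_X\\
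&\ls\|w\|_{V^p}\|\phi\|_X\|\phi'\|_X .
\end{split}
\end{equation}
\end{thm}

\begin{proof}
By \eqref{bil1} and Lemma \ref{l:step},
\[
\|P_{\lambda,\mu}\psi_1\wedge P_{\lambda',\mu'}\psi_2\|_{L^2}\ls(\mu\mu')^{\frac14}\|P_{\lambda,\mu}\psi_1\|_{V^p}\|P_{\lambda',\mu'}\psi_2\|_{V^p}.
\]
Summation gives $\|\psi_1\wedge\psi_2\|_{L^2}\ls\|\psi_1\|_X\|\psi_2\|_X$. So $\cT$ is continuous from $X^3$ to $L^2_tL^1_x$, and by density we may assume bounded Fourier supports.

For \eqref{nonV}, decompose $\phi$ and $\phi'$ and use Proposition \ref{p:tri} with both pairs corresponding to $\phi,\phi'$. Since $\mu^{\frac{1-\sigma}2}\lambda^{\frac\sigma2}=(\mu/\lambda)^{\frac\sigma2}\lambda^\sigma\mu^{\frac12-\sigma}$, the sums in $\mu$ converge.

For \eqref{nonX}, put $a_n(\lambda,\mu)=\lambda^\sigma\mu^{\frac12-\sigma}\|P_{\lambda,\mu}\psi_n\|_{V^p}$. Given input frequencies $(\lambda_n,\mu_n)$, $n=1,2,3$, sort the two lists separately:
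\[
\lambda_{(1)}\le\lambda_{(2)}\le\lambda_{(3)},\qquad\mu_{(1)}\le\mu_{(2)}\le\mu_{(3)}.
\]
Then $\mu_{(n)}\le\lambda_{(n)}$. The output frequency $(\lambda_0,\mu_0)$ satisfies $\lambda_0\ls\lambda_{(3)}$ and $\mu_0\ls\mu_{(3)}$. Apply Proposition \ref{p:tri} with the two smallest $\lambda$'s and the two smallest $\mu$'s. By duality in $\ell^2$, it remains to show that
\[
\sum W\prod_{n=0}^3a_n(\lambda_n,\mu_n)\ls\prod_{n=0}^3\|a_n\|_{\ell^2}
\]
for all $a_0\geq0$, where
\[
W=\Big(\frac{\lambda_0}{\lambda_{(3)}}\Big)^\sigma\Big(\frac{\mu_0}{\mu_{(3)}}\Big)^{\frac12-\sigma}\Big(\frac{\mu_{(1)}}{\lambda_{(1)}}\Big)^{\frac\sigma2}\Big(\frac{\mu_{(2)}}{\lambda_{(2)}}\Big)^{\frac\sigma2}\Big(\frac{\lambda_{(1)}}{\lambda_{(2)}}\Big)^\beta .
\]
The five ratios are bounded and carry positive powers, so we may fix them, together with the two orderings. The remaining variables are $\lambda_{(3)}$, $\mu_{(3)}$ and $\lambda_{(2)}$. Each of the first two occurs in $a_0$ and in one input, and the third occurs in at least two inputs. Cauchy--Schwarz in each variable in turn gives the bound.
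\end{proof}

\begin{proof}[Proof of Theorem \ref{t:small}]
By \eqref{nonX}, the map $\psi\mapsto U(t)f+\cI\cN(\psi)$ is a contraction on a ball of radius $O(\ve)$ in $X^\sigma(\R)$. This gives existence and Lipschitz dependence in $\cH^\sigma$. Each $P_{\lambda,\mu}U(-t)\psi(t)$ has finite $p$-variation and hence has limits as $t\to\pm\infty$. By dominated convergence, $U(-t)\psi(t)$ converges in $\cH^\sigma$.

For two such solutions, \eqref{nonV} gives
\begin{equation}\label{lip}
\|\psi-\psi'\|_{V^p}\ls\|f-f'\|_{L^2}.
\end{equation}
Let $\Delta_hf=f(\cdot+h)-f$. By translation invariance, $\|\Delta_h\psi\|_{V^p}\ls\|\Delta_hf\|_{L^2}$. For $0<s<1$ we have
\[
\|g\|_{\dot H^s}^2=c_s\int_{\R^2}\|\Delta_hg\|_{L^2}^2|h|^{-2-2s}dh .
\]
The assertions in $H^s$ therefore follow from those in $L^2$, by dominated convergence in $h$.

For uniqueness, let $\psi,\psi'\in X^\sigma$ be solutions of any size which agree at a point of $I$. Each term of $\cN(\psi)-\cN(\psi')$ has one entry $w=\psi-\psi'$ or $\bar w$. Split the other two entries at frequency $\nu$. If both are low, use Bernstein's inequality and the $L^1_tL^2_x$ norm. Otherwise use \eqref{nonV}. This yields
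\[
\|w\|_{V^p(I)}\le C_{\psi,\psi'}\big(\nu^2|I|+\|P_{>\nu}\psi\|_X+\|P_{>\nu}\psi'\|_X\big)\|w\|_{V^p(I)} .
\]
Taking $\nu$ large and then $|I|$ small, we get $w=0$ on $I$, and hence everywhere.
\end{proof}

\section{High frequency waves on a smooth background}\label{s:go}

From now on $\sigma=\frac14$, and we work on $[-T,0]$ with waves that focus at the origin. Define
\begin{align*}
\|g\|_{H_\lambda}&=\lambda^{\frac12}\|g\|_{L^2}+\lambda^{-\frac12}\|\nabla g\|_{L^2},\\
\|w\|_{\lambda,I}&=\lambda^{\frac12}\|w\|_{V^p(I)}+\lambda^{-\frac12}\|\nabla w\|_{V^p(I)} .
\end{align*}
Then $\|g\|_{H^{1/2}}\ls\|g\|_{H_\lambda}$ and $\|P_\nu w\|_X\ls\min(\nu/\lambda,\lambda/\nu)^{\frac12}\|w\|_{\lambda,I}$. By \eqref{nonV} and the Leibniz rule,
\begin{equation}\label{cub}
\|\cI\cT(w_1,w_2,w_3)\|_{\lambda,I}\ls\prod_{n=1}^3\|w_n\|_{\lambda,I}.
\end{equation}
If $\psi$ is a fixed smooth solution, then $\|P_\nu\psi\|_X+\|P_\nu\nabla\psi\|_X\le C_\psi\nu^{-1}$. The first bound in \eqref{nonV} thus gives, for any order of the entries and also with $\bar\psi$ in place of $\psi$,
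\begin{equation}\label{quad}
\|\cI\cT(\psi,w_1,w_2)\|_{\lambda,I}\le C_\psi\lambda^{-\beta}\|w_1\|_{\lambda,I}\|w_2\|_{\lambda,I}.
\end{equation}

\subsection{Superpositions of plane waves}
A \emph{profile} is a real function $G(u,\om)$ on $\R\times\Sp^1$ whose Fourier transform $\hat G$ in $u$ belongs to $C_c^\infty((\R\setminus\{0\})\times\Sp^1)$. Constants $C_G$ depend only on $G$. For $\zeta\in L^\infty(\Sp^1;\C)$, we form a superposition of plane waves as in \cite{Tat,BC}:
\[
\Phi[\zeta](t,x)=\int_{\Sp^1}\zeta(\om)G(t-x\cdot\om,\om)e_\om\,d\om .
\]
It solves the massless linear equation, $\overline{\Phi[\zeta]}=\Phi[\bar\zeta]$, and
\begin{equation}\label{FT}
\widehat{\Phi[\zeta]}(t,\xi)=\frac{2\pi}{|\xi|}\sum_\pm e^{\mp it|\xi|}\zeta(\pm\xi^\circ)\hat G(\mp|\xi|,\pm\xi^\circ)e_{\pm\xi^\circ}.
\end{equation}
The two terms are orthogonal, and they are supported in an annulus $\Omega$ which depends only on $G$.

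For $t\le0$ we have
\begin{equation}\label{point}
\la t\ra^{\frac12}|\Phi[\zeta](t,x)|+\la t\ra|e_{-x^\circ}\wedge\Phi[\zeta](t,x)|\le C_G\|\zeta\|_{L^\infty},
\end{equation}
and likewise for $\nabla\Phi[\zeta]$. To see this, let $\vartheta$ be the angle between $\om$ and $-x^\circ$. Then $|t-x\cdot\om|=||t|-|x|\cos\vartheta|$, which is at least $|t|/2$ unless $|x|\ge|t|/2$ and $\vartheta\le\pi/2$. In that region $|e_{-x^\circ}\wedge e_\om|\le\sin\vartheta$. The integrals of $\la|t|-|x|\cos\vartheta\ra^{-2}$ against $d\vartheta$ and $\sin\vartheta\,d\vartheta$ are $O(|x|^{-\frac12})$ and $O(|x|^{-1})$, respectively. This proves \eqref{point}.

For $\zeta=\zeta(t,\om)$ we put
\[
\Phi_\lambda[\zeta](t,x)=\lambda^{\frac12}\Phi[\zeta(t,\cdot)](\lambda t,\lambda x),
\]
so that $\|\Phi_\lambda[\zeta](t)\|_{H_\lambda}\le C_G\|\zeta(t)\|_{L^\infty}$.

\subsection{Transport of amplitudes}
To a smooth solution $\psi$ we associate the real-linear equation
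\begin{equation}\label{trans}
\partial_tz(t,\om)=-2\im\big(\overline{A_\psi(t,\om)}z(t,\om)\big)A_\psi(t,\om).
\end{equation}

\begin{pro}\label{p:go}
Let $\psi$ be a smooth solution on $[-T,0]$, let $G$ be a profile, and let $z$ be a bounded solution of \eqref{trans}. Put $v=\Phi_\lambda[z]$, and let $\psi^\lambda=\psi+v+r$ be the smooth solution of \eqref{real} with $r(-T)=0$.

{\rm i)} Let $0<\delta<T$. For large $\lambda$ the solution $\psi^\lambda$ exists on $[-T,-\delta]$, and $\|r\|_{\lambda,[-T,-\delta]}\to0$ as $\lambda\to\infty$.

{\rm ii)} Suppose that $|z(0,\cdot)|\le2\ve$ with $0<\ve\le\ve_G$. For large $\lambda$ the solution $\psi^\lambda$ exists on $[-T,0]$, and $\|r\|_{\lambda,[-T,0]}\le C_G\ve^3$.

{\rm iii)} In the setting of {\rm ii)}, let $Z$ and $Z^\lambda$ solve \eqref{trans} for $\psi$ and $\psi^\lambda$, with the same bounded data at $t=-T$. Then $Z^\lambda\to Z$ uniformly on $[-T,-\delta]\times\Sp^1$ for each $\delta>0$. With $a=A_{\Phi[z(0)]}$, we have for large $\lambda$, uniformly in $\om$,
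\[
\Big|Z^\lambda(0)-Z(0)+2\int_{-\infty}^0\im\big(\overline{a(s)}Z(0)\big)a(s)\,ds\Big|\le C_G\ve^4|Z(0)| .
\]
\end{pro}

It is essential that $\ve_G>0$ and $C_G$ do not depend on $\psi$. Only the threshold for $\lambda$ does.

\begin{proof}
Constants $C_*$ may depend on everything except $\lambda$, and $o(1)$ refers to $\lambda\to\infty$. Expand
\[
\cN(\psi+w)=\cN(\psi)+\cN'(\psi)w+\mathcal Q(w)+\cN(w),
\]
where $\mathcal Q$ is quadratic in $w$. With $\cE=\cD v-\cN'(\psi)v$ we have
\begin{equation}\label{req}
\cD r=\cN'(\psi)r+\mathcal Q(v+r)+\cN(v+r)-\cE .
\end{equation}
Since $\cD v=\Phi_\lambda[\partial_tz]-MJv$, the quantities $\|\cD v\|_{L^\infty H_\lambda}$, $\|\cE\|_{L^\infty H_\lambda}$ and $\|v\|_{\lambda,[-T,0]}$ are at most $C_*$.

\emph{Step 1: $\|\cI\cE\|_{\lambda,[-T,0]}\to0$.}
Write $\cN'(\psi)w=B_1w+B_2\bar w$, where
\[
B_1w=i(\bar\psi\wedge w)J\psi+i(\bar\psi\wedge\psi)Jw,\qquad B_2w=i(w\wedge\psi)J\psi .
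\]
For a matrix $B(t,x)$ put $B^\sharp(t,\om)=e_\om\cdot B(t,t\om)e_\om$. Then $J^\sharp=0$, $B_1^\sharp=i|A_\psi|^2$ and $B_2^\sharp=-iA_\psi^2$. So \eqref{trans} reads $\partial_tz=B_1^\sharp z+B_2^\sharp\bar z$. Hence $\cE$ is the sum of the terms $\Phi_\lambda[B^\sharp\zeta]-B\Phi_\lambda[\zeta]$ with $(B,\zeta)=(MJ,z)$, $(B_1,z)$, $(B_2,\bar z)$. We claim that each of them satisfies
\begin{equation}\label{aver}
\sup_{t_1}\Big\|\int_{-T}^{t_1}U_0(-t)\big(\Phi_\lambda[B^\sharp\zeta]-B\Phi_\lambda[\zeta]\big)(t)\,dt\Big\|_{H_\lambda}\to0 .
\end{equation}

By Fourier inversion and dominated convergence, it suffices to consider $B=e^{ik\cdot x}b(t)$ with fixed $k$ and $b\in L^1$. Let $V(t)=\Phi[\zeta(t)](0,\cdot)$, and let $\Pi^0_\pm(\xi)$ be the orthogonal projection onto $e_{\pm\xi^\circ}$. Rescaling $x$ turns $H_\lambda$ into $H^1$. It turns the Fourier transform of $U_0(-t)B\Phi_\lambda[\zeta](t)$ into
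\[
\sum_{\pm,\pm'}e^{i\lambda t(\pm|\xi|\mp'|\xi-k/\lambda|)}\,\Pi^0_\pm(\xi)b(t)\Pi^0_{\pm'}(\xi-k/\lambda)\hat V(t,\xi-k/\lambda).
\]
For large $\lambda$ this is supported in a fixed annulus. Outside the exponential we may replace $\xi-k/\lambda$ by $\xi$, with an error $o(1)$ in $L^1_tL^2_\xi$. For equal signs the exponential tends to $e^{\pm itk\cdot\xi^\circ}$, so the term tends to $B^\sharp(t,\pm\xi^\circ)\Pi^0_\pm(\xi)\hat V(t,\xi)$. By \eqref{FT}, these limits add up to the contribution of $\Phi_\lambda[B^\sharp\zeta]$. For opposite signs, the time integrals tend to zero uniformly in $t_1$, by the Riemann--Lebesgue lemma and dominated convergence in $\xi$. This proves \eqref{aver}.

The derivative of $U(-t)U_0(t)$ is $-MU(-t)JU_0(t)$, which is bounded on $H_\lambda$. An integration by parts therefore gives $\|\cI\cE\|_{L^\infty H_\lambda}\to0$. Also, $U(-t)\cI\cE$ has total variation at most $C_*$ in $H_\lambda$. Since $p>1$, its $p$-variation tends to zero.

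\emph{Step 2: Proof of {\rm i)}.}
On $[-T,-\delta]$, \eqref{point} gives
\[
|v|+\lambda^{-1}|\nabla v|\le C_*,\qquad|\bar v\wedge v|+\lambda^{-1}|\nabla(\bar v\wedge v)|\le C_*\lambda^{-\frac12}.
\]
Hence $\|\cN(v)\|_{L^1H_\lambda}\to0$ on this interval, and $\cN'(\psi)$ and $\cN'(v)$ are bounded on $H_\lambda$ by $C_*$. We estimate $\mathcal Q$ by \eqref{quad}, and the terms of $\cN(v+r)$ which are superlinear in $r$ by \eqref{cub}. For $I=[t_0,t_1]\subset[-T,-\delta]$, \eqref{req} then yields
\[
\|r\|_{\lambda,I}\le\|r(t_0)\|_{H_\lambda}+\big(C_*|I|+o(1)\big)\|r\|_{\lambda,I}+C_*\big(\|r\|_{\lambda,I}^2+\|r\|_{\lambda,I}^3\big)+o(1).
\]
The norm $\|r\|_{\lambda,I}$ is continuous in $t_1$, because $r$ is smooth. A continuity argument on finitely many intervals with $C_*|I|\le\frac12$ gives $\|r\|_{\lambda,[-T,-\delta]}\to0$. In particular the $H^1$ norm stays bounded, so $\psi^\lambda$ exists on $[-T,-\delta]$.

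\emph{Step 3: Proof of {\rm ii)}.}
Choose $\delta$, independently of $\lambda$, so small that for $I=[-\delta,t_1]\subset[-\delta,0]$,
\[
\|v\|_{\lambda,I}\le C_G\ve,\qquad\|\cI\cN'(\psi)r\|_{\lambda,I}\le\tfrac12\|r\|_{\lambda,I}.
\]
This is possible because $\|v(0)\|_{H_\lambda}\le C_G\ve$ and $\|\cD v\|_{L^\infty H_\lambda}\le C_*$. By i), Step 1, \eqref{cub} and \eqref{quad},
\[
\|r\|_{\lambda,I}\ls(C_G\ve+\|r\|_{\lambda,I})^3+o(1)(1+\|r\|_{\lambda,I})^2,
\]
with an absolute constant. The continuity argument gives ii).

\emph{Step 4: Proof of {\rm iii)}.}
By \eqref{point}, $|a(s)|\le C_G\ve\la s\ra^{-1}$. Since $|z(t)-z(0)|\le C_*|t|$, it also gives
\[
A_v(t)=a_\lambda(t)+O(C_*\lambda^{-\frac12}),\qquad a_\lambda(t):=\lambda^{\frac12}a(\lambda t).
\]
We estimate $A_r$ by Lemma \ref{l:trace}. Uniformly in $\om$, we obtain
\[
\|A_{\psi^\lambda}-A_\psi\|_{L^2(-T,-\delta)}\to0,\qquad\|A_{\psi^\lambda}-A_\psi-a_\lambda\|_{L^2(-T,0)}\le C_G\ve^3 .
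\]
The first statement and Gronwall's inequality give $|Z^\lambda-Z|\le o(1)|Z(0)|$ on $[-T,-\delta]$.

Now fix $\delta$ with $\|A_\psi\|_{L^2(-\delta,0)}\le\ve^3$ for all $\om$. Then, for large $\lambda$, $|Z^\lambda(-\delta)-Z(0)|\ls\ve^6|Z(0)|$. In $L^2(-\delta,0)$ we have $A_{\psi^\lambda}=a_\lambda+O(C_G\ve^3)$ and $\|a_\lambda\|_{L^2}\le C_G\ve$. Moreover $\|a_\lambda\|_{L^2(-\infty,-\delta)}\to0$. One Picard iteration of \eqref{trans} on $[-\delta,0]$ gives the stated formula.
\end{proof}

\section{Norm inflation and blow-up}\label{s:blow}

\subsection{The endpoint $\sigma=0$}

\begin{proof}[Proof of Theorem \ref{t:infl}]
We construct the solution on $[-2T,-T]$. Take real $g,h\in C_c^\infty(\R)$ with $\|g'\|_{L^2}=1$, $\|h\|_{H^{1/2}}\le\eta/4$ and $h(0)$ large. This is possible because $H^{\frac12}(\R)\not\subset L^\infty$. With $u=L(t+x_1+3T)$, put
\[
\phi=\Big(-\tfrac12L^{-\frac12}g(u)(h'+Mh)(x_2),\ L^{\frac12}g'(u)h(x_2)\Big).
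\]
The terms of order $L^{\frac12}$ in $\cD\phi$ cancel, so $\cD\phi$ and $\partial_2\cD\phi$ are $O(L^{-1})$ in $L^\infty_tL^2_x$. Let $\psi$ be the free wave with $\psi(-2T)=\phi(-2T)$. It is real, and hence a smooth solution of \eqref{real}. For large $L$ we have $\|\psi(t)\|_{\cH^0}\le\eta/2$ for all $t$. For $\om_0=(1,0)$, Lemma \ref{l:trace} applied to $\psi-\phi$ gives
\[
\int_{-2T}^{-T}A_\psi(t,\om_0)^2dt\to\tfrac12h(0)^2\qquad(L\to\infty).
\]
Fix $L$ large, and an arc $\Gamma$ around $\om_0$ on which this integral is at least $h(0)^2/4$.

Since $A_\psi$ is real, the solution of \eqref{trans} with $z(-2T)=i$ is
\[
z(t)=i-2\int_{-2T}^tA_\psi^2\,dt' .
\]
Thus $|z(-T)|\ge h(0)^2/2$ on $\Gamma$. Choose a profile supported in $\R\times\Gamma$ with $\||D_2|^{\frac12}\Phi[1](0)\|_{L^2}=\eta/4$, and apply Proposition \ref{p:go} i) on $[-2T,0]$ with $\delta=T$. By \eqref{FT}, as $\lambda\to\infty$,
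\[
\|\psi^\lambda(-2T)\|_{\cH^0}\le\tfrac34\eta+o(1),\qquad\|\psi^\lambda(-T)\|_{\cH^0}\ge\tfrac18h(0)^2\eta-\tfrac12\eta-o(1).
\]
As $h(0)$ is arbitrarily large, the theorem follows.
\end{proof}

\subsection{The choice of the profile}
For $j\in\{0,1,2\}$, taken modulo $3$, let $\om_j=(\cos\frac{2\pi j}3,\sin\frac{2\pi j}3)$. Let $\Gamma_j$ be the arc of small length $\ell$ centered at $\om_j$, and $\Gamma=\bigcup_j\Gamma_j$. We need a wave whose trace on the rays of $\Gamma_j$ depends essentially only on the amplitudes in $\Gamma_{j+1}$.

\begin{lem}\label{l:prof}
For every $\eta>0$ there are $\ell>0$, a profile $G\neq0$ supported in $\R\times\Gamma$, and real unit vectors $g_\om\in L^2(-\infty,0)$, $\om\in\Gamma$, with the following property. For all $\zeta\in L^\infty(\Sp^1)$ and $\om\in\Gamma_j$,
\[
\|A_{\Phi[\zeta]}(\cdot,\om)-\zeta_{j+1}\,g_\om\|_{L^2(-\infty,0)}\le\eta\|\zeta\|_{L^\infty},\qquad\zeta_{j+1}:=\frac1\ell\int_{\Gamma_{j+1}}\zeta .
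\]
\end{lem}

\begin{proof}
Let $|\zeta|\le1$. We have
\[
A_{\Phi[\zeta]}(s,\om)=\int\zeta(\om')G\big(s(1-\om\cdot\om'),\om'\big)\,(e_\om\wedge e_{\om'})\,d\om' .
\]
By \eqref{eom}, the $L^2_s$ norm of this integral is at most $\|G\|_{L^1_{\om'}L^2_u}$. By density, it suffices to find a real $G\in L^1_{\om'}L^2_u$, supported in $\R\times\Gamma$, with the stated property.

Take a real bump function $b$ of width $\ell^{\frac32}$ with $\|b\|_{L^2}=1$. Then $\|b\|_{L^1}\ls\ell^{\frac34}$ and $\|b'\|_{L^2}\ls\ell^{-\frac32}$. For $u<0$ and $\om'\in\Gamma_{k+1}$, put
\[
G(u,\om')=\sqrt2\,\ell^{-1}|u|^{-\frac12}\,b\Big(\log\frac{|u|}{1-\om_k\cdot\om'}\Big),
\]
and let $G=0$ otherwise. The substitution $s=-e^\tau$, with the weight $e^{\tau/2}$, is an isometry from $L^2(-\infty,0)$ to $L^2(\R)$. By \eqref{eom}, it turns the contribution of $\Gamma_{k+1}$ into
\begin{equation}\label{logtr}
\frac1\ell\int_{\Gamma_{k+1}}\pm\zeta(\om')\,b\big(\tau+L_k(\om,\om')\big)d\om',\qquad L_k(\om,\om')=\log\frac{1-\om\cdot\om'}{1-\om_k\cdot\om'},
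\end{equation}
where $\pm$ is the sign of $e_\om\wedge e_{\om'}$.

If $\om\in\Gamma_k$, this sign is constant. Also $L_k(\om,\om')=L_k(\om,\om_{k+1})+O(\ell^2)$, because $L_k$ is smooth there and $L_k(\om_k,\cdot)=0$. So \eqref{logtr} equals $\pm\zeta_{k+1}b(\tau+L_k(\om,\om_{k+1}))$, up to $O(\ell^{\frac12})$ in $L^2_\tau$. This defines $g_\om$.

If $\om\in\Gamma\setminus\Gamma_k$, let $\vartheta,\vartheta',\vartheta_k$ be the angles of $\om,\om',\om_k$. Then
\[
|\partial_{\vartheta'}L_k|=\Big|\cot\frac{\vartheta'-\vartheta}2-\cot\frac{\vartheta'-\vartheta_k}2\Big|\ge\Big|\sin\frac{\vartheta-\vartheta_k}2\Big|\ge\frac12 .
\]
Thus $L_k(\om,\cdot)$ is monotone on each of the at most two components of $\Gamma_{k+1}\setminus\{\om\}$. It follows that \eqref{logtr} is $O(\ell^{-1}\|b\|_{L^1})$ in $L^\infty_\tau$. It is also $O(\|b\|_{L^1})$ in $L^1_\tau$, and hence $O(\ell^{\frac14})$ in $L^2_\tau$. It remains to take $\ell$ small.
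\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{t:blow}]
We work on $[-T,0]$. Let $\kappa>0$ be a small absolute constant, and fix $G$ from Lemma \ref{l:prof} with $\eta=\kappa^2$. Let $\ve$ be small in terms of $\kappa$ and $G$. Constants in $O(\cdot)$ are absolute.

We construct smooth solutions $\psi_n$ on $[-T,0]$, starting with $\psi_0=0$. Let $Z_n$ solve \eqref{trans} for $\psi_n$, with $Z_n(-T)=e^{ij\pi/3}$ on $\Gamma_j$ for $j=0,1,2$, and $Z_n=0$ off $\Gamma$. The induction hypothesis is that, on $\Gamma_j$,
\begin{equation}\label{ind}
\begin{gathered}
Z_n(0,\om)=\rho_n(\om)\exp\Big(i\Big(\frac{j\pi}3+\frac32n\ve^2+x_n(\om)\Big)\Big),\\
\rho_n\ge e^{n\ve^2/2},\qquad|x_n|\le\kappa .
\end{gathered}
\end{equation}
It holds for $n=0$.

\emph{The induction step.}
By \eqref{ind}, the mean of $Z_n(0)/\rho_n$ over $\Gamma_{j+1}$ has the form
\[
\pm m_j\exp\Big(i\Big(\frac{(j+1)\pi}3+\frac32n\ve^2+y_j\Big)\Big),\qquad|y_j|\le\kappa,\quad\cos\kappa\le m_j\le1 .
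\]
The minus sign occurs for $j=2$ and has no effect in \eqref{trans}. Define
\[
k_j=\frac{\sin(\pi/3)}{m_j\sin(\pi/3+y_j)}=1+O(\kappa),\qquad z_n=\ve k_j\frac{Z_n}{\rho_n}\quad\text{on }\Gamma_{j+1},
\]
and $z_n=0$ off $\Gamma$. Since \eqref{trans} is real-linear, $z_n$ solves it, and $\ve/2\le|z_n(0)|\le2\ve$ on $\Gamma$. Let
\[
\psi_{n+1}=\psi_n+v_n+r_n,\qquad v_n=\Phi_{\lambda_n}[z_n],
\]
be given by Proposition \ref{p:go}, with $\lambda_n$ large.

Let $\om\in\Gamma_j$. The phase of the mean above exceeds that of $Z_n(0,\om)$ by $\vartheta=\frac\pi3+y_j-x_n(\om)$. Proposition \ref{p:go} iii) and Lemma \ref{l:prof} give
\[
\frac{Z_{n+1}(0,\om)}{Z_n(0,\om)}=1+\ve^2(k_jm_j)^2\big(\sin2\vartheta+2i\sin^2\vartheta\big)+O(\kappa^2\ve^2),
\]
where we have absorbed $C_G\ve^4$ into the error. By the choice of $k_j$,
\begin{align*}
(k_jm_j)^2\sin2\vartheta&=\tfrac{\sqrt3}2+O(\kappa),\\
2(k_jm_j)^2\sin^2\vartheta&=\frac32\,\frac{\sin^2(\frac\pi3+y_j-x_n)}{\sin^2(\frac\pi3+y_j)}=\tfrac32-\sqrt3\,x_n+O(\kappa^2).
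\end{align*}
Taking logarithms, we find
\begin{align*}
\log\rho_{n+1}&=\log\rho_n+\ve^2\big(\tfrac{\sqrt3}2+O(\kappa)\big),\\
x_{n+1}&=(1-\sqrt3\,\ve^2)x_n+O(\kappa^2\ve^2).
\end{align*}
For small $\kappa$, this proves \eqref{ind} for $n+1$.

\emph{The choice of $\lambda_n$.}
Put $\Omega_n=\lambda_n\Omega$, $I_n=[-T,-T/(n+2)]$ and $\lambda_{-1}=1$. We take $\lambda_n$ so large that $\Omega_n$ shares no dyadic block with the earlier annuli, and that
\begin{gather}
\|r_n\|_{\lambda_n,I_n}\le2^{-n},\qquad|Z_{n+1}-Z_n|\le2^{-n}\ \text{ on }I_n\times\Sp^1,\label{c1}\\
\lambda_n^{\frac12}\|1_{\Omega_n}(D)\psi_n(0)\|_{L^2}\le\ve^3,\qquad\|\psi_{n+1}-\psi_n\|_{L^\infty L^2}\le2^{-n}\ve^3\lambda_{n-1}^{-\frac12}.\label{c2}
\end{gather}
Here \eqref{c1} comes from Proposition \ref{p:go}. For \eqref{c2} we use that $\psi_n$ is smooth, and that $\|v_n+r_n\|_{L^\infty H_{\lambda_n}}$ is bounded independently of $\lambda_n$.

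\emph{The limit.}
By \eqref{c2}, $\psi_n$ converges in $C([-T,0];L^2)$ to some $\psi$. Let $\delta>0$. By \eqref{c1}, the $Z_n$ are uniformly bounded on $[-T,-\delta]$. So \eqref{ind} gives, on this interval,
\[
\|v_n(t)\|_{H^{1/2}}\ls\|v_n(t)\|_{H_{\lambda_n}}\le C_\delta\,\ve e^{-n\ve^2/2}.
\]
Together with \eqref{c1}, this shows that $\psi_n\to\psi$ in $C([-T,-\delta];H^{\frac12})$. As $H^{\frac12}\subset L^4$, the limit solves \eqref{real} on $[-T,0)$.

The data are $\psi(-T)=\sum_nv_n(-T)$. The $n$-th term has Fourier support in $\Omega_n$, and its $H_{\lambda_n}$ norm is at most $C_G\ve e^{-n\ve^2/2}$. This sequence is bounded by $C_G$ in $\ell^2$ and by $C_G\ve$ in $\ell^\infty$. The Besov bounds follow by interpolation.

At the focus, \eqref{FT} gives $\lambda_n^{1/2}\|v_n(0)\|_{L^2}\ge c_G\ve$ with $c_G>0$. By Proposition \ref{p:go} ii) and \eqref{c2},
\[
\lambda_n^{\frac12}\|1_{\Omega_n}(D)\psi(0)\|_{L^2}\ge c_G\ve-C_G\ve^3\ge\tfrac12c_G\ve\qquad\text{for all }n .
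\]
Hence $\psi(0)\notin H^{\frac12}$. Both $\psi(t)$, as $t\uparrow0$, and $\psi_n(0)$, as $n\to\infty$, converge to $\psi(0)$ in $L^2$. By Fatou's lemma, their $H^{\frac12}$ norms tend to infinity.
\end{proof}

\end{document}
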